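# Pair correlation function of the one-dimensional Riesz gas for −2 < s < 1 and any number of intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for linear statistics of a one-dimensional gas of $N$ particles with repulsion $\mathrm{sign}(s)|x|^{-s}$, in the thermodynamic limit at any fixed temperature. It covers all long-range exponents $-2<s<1$, $s\neq0$, and densities supported on finitely many intervals. For one interval it establishes Beenakker's covariance formula, including its conjectured extension to $-2<s<-1$. For several intervals the answer depends on the sign of $s$. If $s>0$, the particle numbers in the intervals fluctuate freely and linear response remains exact. If $s<0$, they freeze at the integers of lowest electrostatic energy and linear response fails. As an application we find an even–odd effect in the variance of the center of mass in a double well.

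## I. Introduction

The Riesz gas on a line consists of $N$ classical particles that repel through the pair potential $Ju$, with
$$u(x)=\mathrm{sign}(s)\,|x|^{-s}.\tag{1.1}$$
The interaction is long-ranged for $-2<s<1$. This range contains the Coulomb gas ($s=-1$) and, as a limit, the log-gas of random-matrix theory ($s\to0$). Throughout, $s\ne0$.

We let $N\to\infty$ at fixed particle spacing and fixed $\beta J>0$. With the positions written as $Nx_i$, and the confinement scaled accordingly, the Gibbs measure is
$$P\propto e^{-\kappa H},\qquad H=\sum_{i<j}u(x_i-x_j)+N\sum_iV(x_i),\qquad \kappa=\beta JN^{-s}.\tag{1.2}$$
The $x_i$ lie in a container $K$, a finite union of compact intervals on which $V$ is continuous. The walls need not touch the gas. The whole line, with $V(x)\ge cx^2$ at large $|x|$, reduces to this case (App. C).

The limiting density $\rho$, normalized to unity, is the unique minimizer of
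$$\mathcal I(\rho)=\tfrac12\iint u(x-y)\rho(x)\rho(y)\,dx\,dy+\int V\rho\,dx.\tag{1.3}$$
We assume that its support $\Sigma$ consists of $q$ disjoint intervals $\Sigma_k$. Under the hypotheses stated below, the effective potential $\zeta=u*\rho+V-\text{constant}$ is continuous, nonnegative on $K$, and zero on $\Sigma$. We cut $K$ at one point in each gap, obtaining cells $K_k\supset\Sigma_k$. If $K_k$ contains $n_k$ particles, its excess charge is
$$d_k=n_k-N\int_{\Sigma_k}\rho\,dx.\tag{1.4}$$

We are interested in the fluctuations of linear statistics $F=\sum_if(x_i)$ and $G=\sum_ig(x_i)$. For $q=1$ and $|s|<1$, Beenakker [1] obtained their covariance from a linear response argument, extending the Coulomb result of Flack, Majumdar, and Schehr [2]. He conjectured that the answer continues analytically to $-2<s<-1$. Le Doussal and Schehr [3] computed cumulants of monomials in power-law traps for $s>-2$. Forrester [4] diagonalized Beenakker's formula with Gegenbauer polynomials and extended the conjecture to all power sums. The general-$s$ calculations in Refs. [1,3,4] are heuristic and concern a single interval.

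Rigorous results are available on the circle for $0<s<1$ [5], on a connected support at small mesoscopic scales for small $s$ [6], and at the much higher temperature $\kappa\propto1/N$ [7]. For the log-gas, both one interval [8] and several intervals [9,10] are understood.

Here we determine the covariance, with proof, for $-2<s<1$ and any $q$. The two signs of $s$ need different methods. For $s>0$ we match an upper bound, based on a discrete Prékopa–Leindler inequality [11,12], with a lower bound in the spirit of Ginibre's compressibility inequality [13]. The discrete inequality has been used before to prove log-concavity in lattice Coulomb gases [14]. We apply it to counting functions, which makes the external potential drop out. For $s<0$ we adapt the loop-equation method for the log-gas [8,15,16] and add an estimate of the cost of moving a particle between intervals.

## II. Pair correlation function

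Linear response identifies the smoothed pair correlation function with the inverse of $\kappa u$ on the space of allowed density fluctuations [1]. On several intervals there are two candidates for that space.

A neutral charge distribution $\nu$ on $K$ (one with $\int\nu=0$) has energy
$$\mathcal E(\nu)=\iint u(x-y)\nu(x)\nu(y)\,dx\,dy=\frac{\gamma_s}{2\pi}\int|\xi|^{s-1}|\hat\nu(\xi)|^2d\xi,\tag{2.1}$$
where $\gamma_s=2\Gamma(1-s)|\sin(\pi s/2)|$. On such distributions, $\mathcal E^{1/2}$ is equivalent to the norm of the Sobolev space $H^{(s-1)/2}$. We write $\mathcal E(\nu,\nu')$ for the inner product.

Let $\mathcal V$ be the Hilbert space of neutral distributions of finite energy supported in $\Sigma$. Let $\mathcal V_0$ be the subspace of those that are neutral on each $\Sigma_k$ separately. Smooth functions supported in the interior of $\Sigma$ are dense in both spaces, as one sees by shrinking each interval and mollifying. Define
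$$\sigma^2(f)=\sup_{\nu\in\mathcal V}\frac{(\int f\nu)^2}{\mathcal E(\nu)},\qquad \sigma_0^2(f)=\sup_{\nu\in\mathcal V_0}\frac{(\int f\nu)^2}{\mathcal E(\nu)}.\tag{2.2}$$
The two candidate pair correlation functions are the symmetric kernels $R$ and $R_0$ of the quadratic forms $\sigma^2/\kappa$ and $\sigma_0^2/\kappa$. They depend on $V$ only through $\Sigma$.

For $d\in\mathbb R^q$ with zero sum, let $\nu_d\in\mathcal V$ be the distribution of least energy with charge $d_k$ on $\Sigma_k$. Its energy $Q(d)=\mathcal E(\nu_d)$ is a positive definite quadratic form. The $\nu_d$ make up the orthogonal complement of $\mathcal V_0$, so
$$\sigma^2(f)=\sigma_0^2(f)+\sup_d\frac{(\int f\nu_d)^2}{Q(d)}.\tag{2.3}$$
Let $\nu_f\in\mathcal V_0$ represent the functional $\nu\mapsto\int f\nu$ on $\mathcal V_0$. Then there are constants $c_k$ such that
$$u*\nu_f=f-c_k\ \text{ inside }\Sigma_k,\qquad \sigma_0^2(f)=\int f\nu_f,\qquad \int f\nu_d=\sum_kc_kd_k.\tag{2.4}$$

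For one interval the two forms coincide and can be diagonalized. Take $\Sigma=[-1,1]$, put $w=(1-x^2)_+^{(1+s)/2}$, and let $C_j$ be the Gegenbauer polynomials of index $1+s/2$, which are orthogonal with weight $w$. For $|x|<1$,
$$-\frac{d^2}{dx^2}\,u*(wC_j)=\ell_jC_j,\qquad \ell_j=\gamma_s\frac{\Gamma(j+s+2)}{j!}.\tag{2.5}$$
For $0<s<1$ this is the differentiated form of the classical eigenvalue equation for the kernel $|x-y|^{-s}$ (see Ref. [4]). After multiplication by $\mathrm{sign}(s)$, both sides are distributions that depend analytically on $s$. Hence Eq. (2.5) holds for $-2<s<1$.

Expanding $\nu$ in the orthogonal basis $(wC_j)'$ gives
$$\sigma^2(f)=\sum_{j=0}^\infty\frac{\left(\int f'C_jw\,dx\right)^2}{\ell_j\int C_j^2w\,dx}.\tag{2.6}$$
For an interval of length $L$, one maps it onto $[-1,1]$ and multiplies by $(L/2)^s$. For $|s|<1$, Eq. (2.6) is Forrester's form [4] of Beenakker's result.

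## III. Covariance of single-particle observables

**Theorem 1.** *Let $0<s<1$. Suppose that $\rho\in L^p$ for some $p>1/(1-s)$, that $\rho>0$ almost everywhere on $\Sigma$, and that $\zeta$ has at most finitely many zeros outside $\Sigma$. For every Lipschitz function $f$, the variable $\sqrt\kappa\,(F-\langle F\rangle)$ converges, with all its moments, to a centered Gaussian of variance $\sigma^2(f)$. In particular,*
$$\mathrm{CoVar}(F,G)=\iint R(x,y)f(x)g(y)\,dx\,dy+o(1/\kappa).\tag{3.1}$$

No convexity or differentiability of $V$ is needed. The theorem covers soft edges and hard walls. It also covers critical potentials, for which the density has an interior zero or a new interval is about to open. Taking $f$ constant near each $\Sigma_k$ shows that the particle numbers have Gaussian fluctuations of order $N^{s/2}$, governed by $Q$.

For $s<0$ we call $V$ *regular* if it is smooth, $\zeta>0$ on $K\setminus\Sigma$, and $\rho$ is smooth and positive inside $\Sigma$ with the standard behavior at the end points. This means that, at a distance $z$ from an end point, $\rho$ is a smooth positive function times

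- $z^{(1+s)/2}$ at a free end point, which lies in the interior of $K$;
- $z^{(s-1)/2}$ at a wall, which is possible only for $s>-1$.

The harmonic trap is regular [17]. Regular potentials also exist for any prescribed $\Sigma$ in the interior of $K$. To construct one, choose $\rho$ with free end points and put $V=-u*\rho$ on $\Sigma$, which is smooth by Eq. (2.5). Then extend $V$ smoothly, making it large enough away from $\Sigma$.

**Theorem 2.** *Let $-2<s<0$, let $V$ be regular, and let $f$ be smooth. Let $Q_*$ be the minimum of $Q(d)$ over integer vectors $n$ with sum $N$.*

*(a) For every $\eta>0$ there is $c>0$ such that $P[Q(d)\ge Q_*+\eta]\le e^{-c\kappa}$ for large $N$.*

*(b) Conditionally on $n$, the variable*
$$W=\sqrt\kappa\,\Big(F-N\int f\rho-\int f\nu_d\Big)\tag{3.2}$$
*converges to a centered Gaussian of variance $\sigma_0^2(f)$. Each moment converges with error $O(N^{s/2}+N^{-1-s/2})$, uniformly for bounded $d$.*

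The proofs are in Apps. A and B.

Since $\kappa$ grows as a power of $N$, the exceptional event in (a) does not affect any moment. Suppose that the minimizing $n$ is unique and that all other values of $Q$ exceed $Q_*$ by a fixed amount. Then
$$\mathrm{CoVar}(F,G)=\iint R_0(x,y)f(x)g(y)\,dx\,dy+o(1/\kappa).\tag{3.3}$$
For $q=2$, this condition says that $N\int_{\Sigma_1}\rho$ stays away from the half-integers. Equation (3.3) differs from the linear response prediction (3.1) by the last term of Eq. (2.3), which is of leading order.

For $q=1$ the condition is empty, so Eq. (2.6) gives the limiting covariance for all $-2<s<1$. If $f$ is a polynomial, the sum is finite and $|s|\sigma^2(f)$ is analytic in $s$. This proves the continuation to $-2<s<-1$ conjectured in Refs. [1,4].

## IV. Variance of the center of mass

The center of mass of the physical positions $Nx_i$ is $M=\sum_ix_i$. On one interval, only $j=0$ contributes to Eq. (2.6). In terms of the physical length $\mathcal L=NL$ we obtain
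$$\mathrm{Var}\,M=\frac{\mathcal L^{s+2}}{N^2\beta J|s|}\;\frac{\sqrt\pi\,[1+o(1)]}{2^{s+3}\,\Gamma(\frac12-\frac s2)\,\Gamma(2+\frac s2)},\qquad -2<s<1.\tag{4.1}$$
This is the expression of Ref. [1].

As a check, consider $V=cx^2/2$ with $c=\ell_0/\int w$, for which $\rho\propto w$. The center of mass then decouples and has variance exactly $1/(\kappa c)$, in agreement with Eq. (2.6).

Now consider a symmetric double well, with $\Sigma=[-b,-a]\cup[a,b]$. For $s>0$, Theorem 1 gives $\mathrm{Var}\,M\simeq\sigma^2(x)/\kappa$ for either parity of $N$.

For $s<0$ and even $N$, the charges freeze at $d=0$. For odd $N$, there are two minimizers $d=\pm(-\frac12,\frac12)$, equally likely by symmetry. With $D=\int x\,\nu_{(-1,1)}$, Theorem 2 gives
$$\mathrm{Var}\,M=\begin{cases}N^{s}\,[\sigma_0^2(x)+o(1)]/\beta J,&N\text{ even},\\[2pt] D^2/4+o(1),&N\text{ odd}.\end{cases}\tag{4.2}$$

In the Coulomb gas $\mathcal E(h')=2\int h^2$, so $\sigma_0^2(x)=b-a$ and $D=2a$. The variance therefore alternates between $(b-a)/(\beta JN)$ and $a^2$. Linear response would give $b/(\beta JN)$, which is wrong for both parities.

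## V. Conclusion

The covariance of linear statistics of the long-range Riesz gas is fixed by the support of the density and, for $s<0$, by the integrality of the particle numbers. On one interval, a single formula holds from $s=-2$ to $s=1$.

On several intervals, the cost $\kappa Q/2$ of transferring a particle scales as $N^{-s}$. It vanishes for $s>0$, where the pair correlation function is $R$. It diverges for $s<0$, where the pair correlation function is $R_0$ except near ties between integer vectors. The log-gas, whose particle numbers follow a discrete Gaussian law [9,10], is the borderline case.

We have not determined the relative weights of nearly tied vectors when no symmetry relates them. Critical potentials for $s<0$, and the regime $s\ge1$, are also outside our results.

## Appendix A: Proof of Theorem 1

Here $\kappa\to0$ and $\kappa N=\beta JN^{1-s}\to\infty$. Put $\Lambda(t)=\ln\langle e^{t\sqrt\kappa(F-\langle F\rangle)}\rangle$. We prove, for each real $t$, that
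$$\limsup_N\,[\Lambda(t)+\Lambda(-t)]\le t^2\sigma^2(f),\qquad \liminf_N\Lambda''(t)\ge\sigma^2(f).\tag{A1}$$
Since $\Lambda(0)=\Lambda'(0)=0$ and $\Lambda''\ge0$, the second inequality and Fatou's lemma give $\liminf\Lambda(\pm t)\ge t^2\sigma^2/2$. The first then forces $\Lambda(t)\to t^2\sigma^2/2$, which implies the theorem.

Write $X=\sum_i\delta_{x_i}$, and $X_i$ for $X$ with particle $i$ removed. On the set of intervals $I=(y,z]$, define the positive measure $\omega(dI)=u''(z-y)\,dy\,dz$. The identity $u(x)=\int_0^\infty u''(\ell)(\ell-|x|)_+d\ell$ gives
$$\mathcal E(\nu)=\int\nu(I)^2\,\omega(dI),\qquad \sum_{i<j}u(x_i-x_j)=\int\binom{X(I)}2\omega(dI).\tag{A2}$$

### 1. A priori estimates

In this subsection and in Sec. A3, averages carry the extra weight $e^{t\sqrt\kappa F}$. This amounts to replacing $V$ by $V_t=V-tf/(N\sqrt\kappa)$.

For a configuration $Z$, put $\phi_Z=u*Z+NV_t$ and
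$$\lambda_Z(x)=\exp\Big[-\kappa\Big(\phi_Z(x)-\int\phi_Z\rho\Big)\Big].$$
Given $X_i$, the density of $x_i$ is $\pi_{X_i}=\lambda_{X_i}/\int_K\lambda_{X_i}$. Jensen's inequality gives
$$\int_K\lambda_Z\ge c_0:=e^{-\int\rho\ln\rho}.\tag{A3}$$
Let $K_r$ be the set of points of $K$ within distance $r$ of the zeros of $\zeta$.

**Lemma 1.** *(i) $X/N\to\rho$ weakly in probability, and $u(x_1-x_2)$ is uniformly integrable. (ii) For each $r>0$, all particles lie in $K_r$ with probability tending to one. (iii) $\langle\ln_+\lambda_{X_1}(x_1)\rangle\le C$.*

*Proof.* (i) The Gibbs variational principle with trial state $\rho^{\otimes N}$ gives $\langle H\rangle\le N^2\mathcal I(\rho)+CN/\kappa$. Let $\mathcal I_A$ be $\mathcal I$ with $u$ replaced by $\min(u,A)$. Then
$$N^{-2}H=\mathcal I_A(X/N)-\frac A{2N}+N^{-2}\sum_{i<j}[u(x_i-x_j)-A]_+ .$$
The functionals $\mathcal I_A$ are continuous and increase to $\mathcal I$. Hence every limit law of $X/N$ is concentrated on the minimizer $\rho$. It follows that $\limsup_N\langle[u(x_1-x_2)-A]_+\rangle\le2[\mathcal I(\rho)-\mathcal I_A(\rho)]$, which vanishes as $A\to\infty$.

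(ii) The function
$$(\mu,x)\mapsto u*\mu(x)+V(x)-\int(u*\rho)\mu-\int V\rho$$
is lower semicontinuous and equals $\zeta(x)$ at $\mu=\rho$. It therefore exceeds some $\eta>0$ for $x\notin K_r$ and $\mu$ in a weak neighborhood of $\rho$. If $X_i/N$ lies in that neighborhood, Eq. (A3) gives $\pi_{X_i}\le Ce^{-\eta\kappa N}$ outside $K_r$. Now sum over $i$ and use (i).

(iii) Put $n=X(I)$ and $m=N\rho(I)$. Substitution gives
$$\sum_i\ln\lambda_{X_i}(x_i)=-\kappa\int[(n-m)^2-n]\,\omega(dI)-\kappa\sum_i(N\zeta+u*\rho)(x_i)+O(N).$$
The last sum is nonnegative. We bound the integral from below, distinguishing intervals by their length $\ell$.

For $\ell>1/N$, use $(n-m)^2-n\ge-n$ and $\int n\,dy=N\ell$. For $\ell\le1/N$, use $(n-m)^2-n\ge-2m\,1_{n\ge1}$ together with Hölder's inequality,
$$\int m\,1_{n\ge1}\,dy\le\|\rho\|_p(N\ell)^{2-1/p}.$$
Because $1-1/p>s$, both ranges contribute at least $-CN^{1+s}$. By exchangeability, $\langle\ln\lambda_{X_1}(x_1)\rangle\le C$.

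The negative part of the logarithm has bounded mean, by Eq. (A3) and $\lambda\ln(1/\lambda)\le1$. This proves (iii). ∎

### 2. Upper bound

We use the following inequality (Ref. [11], and Theorem 1.2 of Ref. [12]). Suppose that $f_1,\dots,f_4:\mathbb Z^j\to[0,\infty)$ satisfy
$$f_1(h)f_2(h')\le f_3\big(\lfloor\tfrac{h+h'}2\rfloor\big)\,f_4\big(\lceil\tfrac{h+h'}2\rceil\big)\quad\text{for all }h,h',\tag{A4}$$
with coordinatewise rounding. Then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

Place the particles on distinct sites of a fine grid in $K_r$, and encode a configuration by its counting function $h(x)=X((-\infty,x])$. If $h,h'$ encode $X,X'$, the two rounded averages encode $N$-particle configurations $Y,Y'$. These are obtained by merging $X$ with $X'$ and dealing out the particles alternately.

We have $Y+Y'=X+X'$, so the external potential is unchanged. Also $|Y(I)-Y'(I)|\le1$ for every interval. With $\nu=X-X'$, Eq. (A2) therefore gives
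$$H(X)+H(X')-H(Y)-H(Y')=\int\Big\lfloor\frac{\nu(I)^2}4\Big\rfloor\omega(dI)\ge\tfrac14\mathcal E_r(\nu)-C_r.\tag{A5}$$
Here $\mathcal E_r$ is the integral for $\mathcal E$ in Eq. (A2), restricted to $|I|>r$. The constant $C_r$ is finite because $\nu(I)=0$ unless an end point of $I$ lies in the convex hull of $K$.

Let $\sigma_r^2$ be the supremum of $(\int f\nu)^2/\mathcal E_r(\nu)$ over neutral measures on $K_r$. Then
$$t\sqrt\kappa\int f\nu-\tfrac14\kappa\,\mathcal E_r(\nu)\le t^2\sigma_r^2.$$
Thus Eq. (A4) holds with $f_{1,2}=e^{-\kappa H\pm t\sqrt\kappa F}$ and $f_3f_4$ equal to $e^{t^2\sigma_r^2+\kappa C_r}$ times the product of the Boltzmann weights of $Y$ and $Y'$. All four functions are set to zero on sequences that encode no configuration. Letting the mesh tend to zero, we find for the gas conditioned to lie in $K_r$ that
$$\ln\langle e^{t\sqrt\kappa F}\rangle_{K_r}+\ln\langle e^{-t\sqrt\kappa F}\rangle_{K_r}\le t^2\sigma_r^2+\kappa C_r.\tag{A6}$$

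To control $\sigma_r$, write $\nu=h'$, with $h$ supported in the hull of $K$. Intervals with one end far outside the hull give $\mathcal E_r(h')\ge c\|h\|_2^2$, uniformly for bounded $r$. Since $\int f\nu=-\int f'h$, each $\sigma_r$ is finite.

Take $r$ so large that $K_r=K$. Equation (A6) and $\Lambda\ge0$ then show that $\Lambda(t)$ is bounded in $N$ for every $t$. The variables $e^{t\sqrt\kappa(F-\langle F\rangle)}$ are therefore uniformly integrable. By Lemma 1(ii), conditioning on any $K_r$ changes their means by $o(1)$. Hence $\limsup[\Lambda(t)+\Lambda(-t)]\le t^2\sigma_r^2$ for every $r>0$.

It remains to let $r\to0$. Choose near-maximizers $h_r$ with $\mathcal E_r(h_r')=1$. Along a subsequence they converge weakly in $L^2$ to some $h$. Lower semicontinuity of each $\mathcal E_r$, followed by monotone convergence, gives $\mathcal E(h')\le1$.

The distribution $h'$ is supported on the zeros of $\zeta$. Since $h\in H^{(1+s)/2}$ is continuous, $h'$ has no mass at the isolated zeros, so $h'\in\mathcal V$. Therefore $\limsup_{r\to0}\sigma_r^2\le\sigma^2(f)$. This proves the first inequality in Eq. (A1).

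### 3. Lower bound

Fix a continuous function $g$ with $\int g\rho=0$, and a large number $A$. Let $\chi$ be a Lipschitz function with values in $[0,1]$ that equals $0$ below $c_0/4$ and $1$ above $c_0/2$. Define
$$\theta_Z=\frac1{1+\lambda_Z/A},\qquad b_Z=\int_K\theta_Z\lambda_Z,\qquad m_Z=\frac{\chi(b_Z)}{b_Z}\int_Kg\,\theta_Z\lambda_Z,$$
$$a_Z(x)=\theta_Z(x)\,[\chi(b_Z)g(x)-m_Z].$$
Then $\int a_Z\lambda_Z=0$, $|a_Z|\le C$, and $|a_Z\lambda_Z|\le CA$.

Adding a particle at $y$ changes $\ln\lambda_Z(x)$ by $-\kappa[u(x-y)-u*\rho(y)]$. Both $\theta$ and $\theta\lambda/A$ are bounded Lipschitz functions of $\ln\lambda$. Hence $b_Z$ and $m_Z$ change by $O(A\kappa)$, and
$$|a_{Z+\delta_y}(x)-a_Z(x)|\le C\min\{1,\kappa u(x-y)\}+CA\kappa.\tag{A7}$$

Put $\Delta_i=a_{X_i}(x_i)$ and $S=\sum_i\Delta_i$. Each $\Delta_i$ has zero mean given $X_i$. We will apply the Cauchy–Schwarz inequality to $F$ and $S$. Below, $\varepsilon$ denotes any quantity with $\lim_{A\to\infty}\limsup_N|\varepsilon|=0$.

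*The covariance of $F$ and $S$.* By Lemma 1(iii), $\langle1-\theta_{X_1}(x_1)\rangle=\varepsilon$. Since $b_Z\ge c_0\int\theta_Z\pi_Z$, also $\langle1-\chi(b_{X_1})\rangle=\varepsilon$. Thus $\Delta_1$ equals $g(x_1)-m_{X_1}$ up to an $L^1$ error $\varepsilon$.

From $\langle\Delta_1m_{X_1}\rangle=0$, exchangeability, and Lemma 1(i), we get
$$\langle m_{X_1}^2\rangle=\langle g(x_1)m_{X_1}\rangle+\varepsilon=\Big\langle m_X\,N^{-1}\sum_ig(x_i)\Big\rangle+\varepsilon=\varepsilon.$$
Consequently $\langle|\Delta_1-g(x_1)|\rangle=\varepsilon$, and
$$\mathrm{CoVar}(F,S)=N\langle f(x_1)\Delta_1\rangle=N\Big(\int fg\rho+\varepsilon\Big).\tag{A8}$$

*The variance of $S$.* Let $Y$ be $X$ without particles 1 and 2. Put $\alpha_i=a_Y(x_i)$ and $u_{12}=u(x_1-x_2)$. Since $\langle\Delta_1\alpha_2\rangle=\langle\alpha_1\Delta_2\rangle=0$,
$$\langle\Delta_1\Delta_2\rangle=\langle(\Delta_1-\alpha_1)(\Delta_2-\alpha_2)\rangle-\langle\alpha_1\alpha_2\rangle.$$
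The first term is $o(\kappa)$, by Eq. (A7) and the uniform integrability of $u_{12}$.

Given $Y$, the pair $(x_1,x_2)$ has density proportional to $\lambda_Y(x_1)\lambda_Y(x_2)e^{-\kappa u_{12}}$. Hence $\langle\alpha_1\alpha_2e^{\kappa u_{12}}\rangle=0$, and
$$-\langle\alpha_1\alpha_2\rangle=\langle\alpha_1\alpha_2(e^{\kappa u_{12}}-1)\rangle.$$

We split this average at $|x_1-x_2|=r$. If $a_Y\neq0$, then $b_Y\ge c_0/4$. The normalization of the pair density is then at least $b_Y^2-CA^2\kappa\ge c_0^2/32$ for large $N$. So the region $|x_1-x_2|\le r$ contributes at most $CA^2\kappa r^{1-s}$.

In the remaining region, $e^{\kappa u_{12}}-1=\kappa u_{12}+O_r(\kappa^2)$. Replacing $\alpha_i$ by $g(x_i)$ costs $\kappa\varepsilon$ uniformly in $r$, again by uniform integrability. Letting $N\to\infty$ and then $r\to0$, and using $N=o(\kappa N^2)$ for the diagonal terms, we obtain
$$\langle S^2\rangle\le\kappa N^2\,[\mathcal E(g\rho)+\varepsilon].\tag{A9}$$

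Equations (A8) and (A9), with $A\to\infty$, give
$$\liminf_N\Lambda''(t)=\liminf_N\kappa\,\mathrm{Var}\,F\ge\frac{(\int fg\rho)^2}{\mathcal E(g\rho)}.$$
Because $\rho>0$ almost everywhere on $\Sigma$, the functions $g\rho$ are dense among the neutral elements of $L^p(\Sigma)$. They are therefore dense in $\mathcal V$. Taking the supremum over $g$ completes the proof of Eq. (A1). ∎

## Appendix B: Proof of Theorem 2

Now $u$ is continuous, $u(0)=0$, and $\kappa\to\infty$. With $X=\sum_i\delta_{x_i}$ and $\nu=X-N\rho$, we have the exact splitting
$$\mathcal H:=H-N^2\mathcal I(\rho)=\tfrac12\mathcal E(\nu)+N\int\zeta X\ \ge0.\tag{B1}$$

### 1. Deterministic estimates

For smooth functions $\phi$ and $\Phi$,
$$\Big|\int\phi\,\nu\Big|\le C\sqrt{\mathcal H},\qquad \Big|\iint\Phi(x,y)u(x-y)\nu(x)\nu(y)\Big|\le C\mathcal H,\qquad |d|^2\le C\mathcal H.\tag{B2}$$

The first bound is Sobolev duality.

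For the second, cut $u$ off smoothly at large distances, so that its Fourier transform is $O((1+|\xi|)^{s-1})$. It then defines a bounded bilinear form on $H^{(s-1)/2}$. Expand $\Phi$ in a double Fourier series on a square containing $K\times K$. The coefficients decay faster than any power. Multiplication by $e^{i\xi x}$ has norm at most $C(1+|\xi|)^{(1-s)/2}$ on that space, so the series of bounds converges.

For the third, choose a smooth function that equals $1_{K_k}$ near $\Sigma$. It differs from $1_{K_k}$ by at most $C\zeta$. Hence $|d_k|\le C\sqrt{\mathcal H}+C\mathcal H/N$. Combining this with $|d_k|\le N$ gives the claim.

**Lemma 2.** *For smooth $f$, put $\tilde F=W/\sqrt\kappa$. There is a smooth function $\psi$, vanishing on the boundaries of all cells, such that $\int f'\psi\rho=\sigma_0^2(f)$ and*
$$\Big|\sum_i\psi(x_i)\,\partial_iH-N\tilde F\Big|\le C\mathcal H.\tag{B3}$$

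*Proof.* Let $\nu_k$ be the part of $\nu_f$ on $\Sigma_k$. By Eq. (2.4), $u*\nu_k$ agrees inside $\Sigma_k$ with a function $f_k$ that is smooth on the closed interval, because the other intervals contribute smooth potentials.

Map $\Sigma_k$ onto $[-1,1]$ and expand $f_k'=\sum_ja_jC_j$. The $a_j$ decay faster than any power, while the derivatives of $C_j$ grow polynomially in $j$. Hence $h_k=w\sum_ja_jC_j/\ell_j$ is $w$ times a smooth function.

By Eq. (2.5), $\nu_k+h_k'$ is a neutral distribution of finite energy on $\Sigma_k$ whose potential is constant inside $\Sigma_k$. It is orthogonal to a dense set, so it vanishes. Thus $\nu_f=-h'$ with $h=\sum_kh_k$.

By regularity of $V$, the function $\psi=h/\rho$ is smooth on $\Sigma$ and vanishes at any wall touched by the gas. Extend it smoothly so that it vanishes on all cell boundaries. Equation (2.4) gives $\int f'\psi\rho=\sigma_0^2(f)$.

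Define
$$T(x,y)=[\psi(x)-\psi(y)]\,u'(x-y)=-s\,\frac{\psi(x)-\psi(y)}{x-y}\,u(x-y),$$
$$\Xi(x)=\psi(x)V'(x)+\int T(x,y)\rho(y)\,dy.$$
Substituting $X=N\rho+\nu$ gives
$$\sum_i\psi(x_i)\partial_iH=N\int\Xi\,\nu+\tfrac12\iint T\,\nu\,\nu.\tag{B4}$$
The term of order $N^2$ is absent because it is the variation of $\mathcal I$ at its minimizer under the displacement $\psi$. The last term is $O(\mathcal H)$ by Eq. (B2).

Inside $\Sigma_k$ we have $\Xi=\psi\zeta'-(u*h)'=f-c_k$. In view of Eqs. (2.4) and (B1), it remains to prove
$$|f-c_k-\Xi|\le C\zeta\quad\text{on }K_k.\tag{B5}$$
This needs an argument only just outside a free end point. Let $z$ be the distance to it, and put $\alpha=(3-s)/2$.

A kernel $\Phi(x,y)u(x-y)$ with smooth $\Phi$ defines a pseudodifferential operator of order $s-1$. Such an operator raises the local Hölder–Zygmund exponent, positive or negative, by $1-s$ [18]. Near the end point, $\rho$ has exponent $(1+s)/2$. Hence $\Xi$ and $\zeta$ are of class $C^\alpha$ there. (At $s=-1$ they have bounded second derivatives, since $u''=-2\delta$.)

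Both $f-c_k-\Xi$ and $\zeta$ vanish on one side of the end point. Their derivatives of order less than $\alpha$ therefore vanish at it, and the left side of Eq. (B5) is $O(z^\alpha)$.

For the right side, we differentiate $\zeta$ in the outward direction. Near the end point:

- if $s>-1$, then $u''>0$ and $\zeta''\ge c\int_0^z(z+y)^{-s-2}y^{(1+s)/2}dy-C\ge c'z^{\alpha-2}$;
- if $s=-1$, then $\zeta''=V''$, which tends to twice the positive edge value of $\rho$;
- if $s<-1$, then $u'''>0$ on the positive axis, and in the same way $\zeta'''\ge c'z^{\alpha-3}$.

In each case integration gives $\zeta\ge cz^\alpha$, which proves Eq. (B5). ∎

### 2. Energy bound

Let $Z_n$ be the integral of $e^{-\kappa\mathcal H}$ over configurations with particle numbers $n$. For a fixed smooth $\phi$ and $0\le\tau\le1$, let $\langle\cdot\rangle_{n,\tau}$ be the average over these configurations with the extra weight $e^{-\kappa\tau\int\phi\nu}$. We omit $\tau$ when it is zero. Put
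$$B=N^{1+s}+1+|d|^2.$$
We claim that
$$Z_n\ge e^{-C\kappa B},\qquad \langle e^{\kappa\mathcal H/2}\rangle_{n,\tau}\le e^{C\kappa B}.\tag{B6}$$

As a trial state, divide each $\Sigma_k$ into $n_k$ intervals $I_i$ of equal $\rho$-mass. Place one particle in each, independently and with density proportional to $\rho$, and label the particles at random. The entropy of this state is at least $-CN$, and $N\le C\kappa B$.

The mean of $\nu$ in this state has energy $O(|d|^2)$. The independent fluctuations add at most $\sum_i|I_i|^{|s|}\le C(N^{1+s}+1)$. The variational principle therefore bounds the integrals of $e^{-\kappa\mathcal H}$ and $e^{-2\kappa\mathcal H}$ from below by $e^{-C\kappa B}$.

By Eq. (B2), $|\int\phi\nu|\le\mathcal H/2+C$. The numerator of the average in Eq. (B6) is thus at most $|K|^Ne^{C\kappa}$, and its denominator is at least $e^{-C\kappa B}$. This proves the claim. In particular, every $L^m$ norm of $\mathcal H$ is $O(B)$.

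### 3. Gaussian fluctuations

We integrate by parts along the vector field $\psi$, at fixed $n$. There are no boundary terms, so
$$\Big\langle W^m\sum_i[\kappa\psi(x_i)\partial_iH-\psi'(x_i)]\Big\rangle_n=m\sqrt\kappa\,\Big\langle W^{m-1}\sum_i(\psi f')(x_i)\Big\rangle_n.$$
Divide by $N\sqrt\kappa$ and use Eqs. (B2) and (B3):
$$\langle W^{m+1}\rangle_n=m\big\langle W^{m-1}[\sigma_0^2+O(\sqrt{\mathcal H}/N)]\big\rangle_n+\big\langle W^m\,O(\sqrt\kappa\,\mathcal H/N+\kappa^{-1/2})\big\rangle_n.\tag{B7}$$
For bounded $d$, Eq. (B6) shows that both error factors are $O(N^{s/2}+N^{-1-s/2})$ in every $L^m$ norm.

For odd $m$, Hölder's inequality applied to Eq. (B7) shows that the even moments of $W$ are bounded. Equation (B7) then reduces to the Gaussian moment recursion, with the stated error. This proves part (b).

For part (a) we need a variant. Apply Lemma 2 to $\phi$, and call the resulting variable $\tilde F_\phi$. Integration by parts with $m=0$ in the tilted measure gives
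$$\langle\tilde F_\phi\rangle_{n,\tau}=-\tau\sigma_0^2(\phi)+O(B/N).$$
Integrating over $\tau$, we find
$$\ln\big\langle e^{-\kappa\int\phi\nu}\big\rangle_n=\kappa\Big[-\int\phi\,\nu_d+\tfrac12\sigma_0^2(\phi)+O(B/N)\Big].\tag{B8}$$

### 4. Freezing of the particle numbers

Let $e$ be the change in $n$ when one particle moves from $K_k$ to $K_l$. We show that, uniformly for $|d|\le N^{2/3}$,
$$\ln\frac{Z_{n+e}}{Z_n}\ge-\frac\kappa2\,[Q(d+e)-Q(d)]-o(\kappa)(1+|d|).\tag{B9}$$

Fix $\eta>0$. Take smooth probability densities $\chi_k,\chi_l$ supported inside $\Sigma_k,\Sigma_l$, and put
$$\mu=\chi_l-\chi_k,\qquad \phi=u*\mu,\qquad g=\chi_k/\rho.$$
Since $u$ is continuous, the supports can be chosen so narrow that $\mathcal E(\delta_y-\delta_x)\le\mathcal E(\mu)+2\eta$ for $x\in\mathrm{supp}\,\chi_k$ and $y\in\mathrm{supp}\,\chi_l$. Constants may now depend on $\eta$.

Let $\Delta_{i,y}$ be the change in $H$ when $x_i$ is moved to $y$. Singling out one particle in $K_l$, and inserting $1=\int\chi_k$, gives
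$$(n_l+1)\frac{Z_{n+e}}{Z_n}=\Big\langle\sum_i\chi_k(x_i)\int_{K_l}e^{-\kappa\Delta_{i,y}}dy\Big\rangle_n\ge c\,\Big\langle\sum_ig(x_i)\int\chi_l(y)\,e^{-\kappa\Delta_{i,y}}dy\Big\rangle_n.$$
On the supports, Eq. (B1) gives
$$\Delta_{i,y}\le u*\nu(y)-u*\nu(x_i)+\tfrac12\mathcal E(\mu)+\eta.$$

Restrict the average to the event $\mathcal H\le C_1B$. There Eq. (B2) gives $\sum_ig(x_i)=N+O(\sqrt B)\ge N/2$, and
$$\frac{\sum_ig(x_i)\,u*\nu(x_i)}{\sum_ig(x_i)}=\int\chi_k\,(u*\nu)+O(B/N).$$
We apply Jensen's inequality to the weighted average over $i$ and $y$. For large $C_1$, the event has probability at least $\frac12$ under $\langle\cdot\rangle_{n,1}$, by Eq. (B6). Hence
$$\frac{Z_{n+e}}{Z_n}\ge c\,e^{-\kappa[\mathcal E(\mu)/2+\eta+CB/N]}\,\big\langle e^{-\kappa\int\phi\nu}\big\rangle_n.$$

The orthogonal decomposition $\mu=\nu_e+\mu_0$, with $\mu_0\in\mathcal V_0$, gives
$$\sigma_0^2(\phi)=\mathcal E(\mu)-Q(e),\qquad \int\phi\,\nu_d=\mathcal E(\nu_e,\nu_d).$$
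On inserting Eq. (B8), the self-energy $\mathcal E(\mu)$ cancels. What remains is $-\frac\kappa2[Q(d+e)-Q(d)]$, with an error of at most $\kappa\eta+C(\kappa B/N+1)$. Since $B/N=o(1)(1+|d|)$ and $\eta$ is arbitrary, Eq. (B9) follows.

Let $n_*$ minimize $Q$. Its excess charges are bounded. Any $n$ with $|d|^2\le N$ can be joined to $n_*$ by $O(1+|d|)$ moves, along which the excess charges remain $O(1+|d|)$. Summing Eq. (B9) along this path gives
$$P(n)\le\frac{Z_n}{Z_{n_*}}\le\exp\Big(-\frac\kappa2[Q(d)-Q_*]+o(\kappa)(1+|d|^2)\Big).$$
If $Q(d)\ge Q_*+\eta$, then $Q(d)-Q_*\ge c_\eta(1+|d|^2)$. The total probability of all such $n$ with $|d|^2\le N$ is therefore at most $e^{-c\kappa}$.

Finally, $|d|^2>N$ implies $\mathcal H\ge cN$, by Eq. (B2). This event has probability at most $|K|^Ne^{-c\kappa N}/Z_{n_*}\le e^{-c'\kappa N}$, by Eq. (B6). Part (a) follows. ∎

## Appendix C: The whole line

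Let $V$ be continuous on $\mathbb R$, with $V(x)\ge cx^2$ for large $|x|$. Given the other particles, $x_1$ has density proportional to $e^{-\kappa\phi}$, where $\phi(x)=\sum_{j>1}u(x-x_j)+NV(x)$. Jensen's inequality on $[0,1]$ gives $\int e^{-\kappa\phi}\ge e^{-C\kappa N}$.

If $x_1$ is the outermost particle, then $u(x_1-x_j)\ge-(2|x_1|)^{|s|}$, which is negligible against $V(x_1)$ at large $|x_1|$. The outermost particle therefore has density at most $Ne^{-c\kappa Nx^2/2}$ for $|x|\ge A$, if $A$ is large enough.

For polynomially bounded $f$, conditioning on $K=[-A,A]$ thus changes each moment of $F$ by less than any inverse power of $N$. The limit laws and covariance formulas of Sec. III carry over.
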